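# Degeneration and monodromy of the quantum connection for arbitrary quivers

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every quiver, with loops and multiple edges allowed, we compute the monodromy of the quantum connection of its Nakajima varieties. In the Gamma framing by equivariant K-theory, the monodromy around a wall is $\hbar^{-\dim X/2}$ times the Drinfeld element of the wall $R$-matrix. We also prove, for every quiver, that the Okounkov–Smirnov quantum difference equation degenerates to the quantum connection.

## 1. Introduction

For the instanton moduli spaces, Zhu [Z1] obtained two results.

- **(D)** The quantum difference equation of [OS] degenerates to the quantum (Dubrovin) connection.
- **(M)** The monodromy of this connection is given by the operators $\mathbf m((1\otimes S)\mathsf R_{21}^{-1})$ built from the wall $R$-matrices.

As an application he identified the Maulik–Okounkov algebra of the Jordan quiver with quantum toroidal $\mathfrak{gl}_1$. That application has since been extended to all quivers [Z4].

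**Previous results.** To my knowledge, (D) and (M) were known only in the following cases.

- (D) was proved in finite type by Balagović [Ba], and for the Jordan and cyclic quivers by Zhu [Z1–Z3].
- (M) was proved for $\mathfrak{sl}_2$ by Gautam and Toledano Laredo [GT], for $\mathrm{Hilb}^n(\mathbb C^2)$ by Smirnov [Sm] following [OP], and for the Jordan and cyclic quivers by Zhu [Z1–Z3].

Bezrukavnikov and Okounkov have also announced a comparison of the monodromy with derived equivalences when the torus fixed points are isolated; see [OS, §1.1] and [O2]. For general quivers, both (D) and (M) are stated as open in [Z5, §1.2]. Conjecture (M) goes back to [TL] and [MO, §1.6.2].

**What is new.** Theorems A and B in §2.5 prove (M) and (D) for the Nakajima varieties of *every* quiver, for all dimension vectors, with the standard stability condition. This includes wild quivers and varieties with non-isolated fixed loci. We do not treat the non-geometric modules that the conjectures of [Z5] also cover.

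**Method.** We show that the flat sections attached to K-theoretic stable envelopes are the Beals–Coifman solutions [BC] of the connection along a line. This gives a coproduct formula for the monodromy, and a rigidity lemma then identifies it.

Several ideas are borrowed. The Gamma framing comes from [Ir, OP], and the combination of periodicity with asymptotics from [OP]. Pole cancellation for stable envelopes comes from [AO1], and the use of an extra framing of dimension $v$ from [AO2]. The principle that transport along a ray respects stable envelopes of the corresponding slope is due to Bezrukavnikov and Okounkov. The proofs do not use [Sm] or [Z1–Z5].

## 2. Setting and results

### 2.1. Quiver varieties

Fix a quiver with vertex set $I$ and Cartan matrix $C$. Write $\beta>0$ for $\beta\in\mathbb N^I\setminus\{0\}$, and let $\alpha_i$ be the coordinate vectors.

Let $X=\mathcal M(v,w)$ be the Nakajima variety, where stability means that $W$ generates $V$. Put
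$$d=\tfrac12\dim X=(v,w)-\tfrac12(v,Cv).$$
The torus $T$ scales the framing, the edges and the symplectic form. We have
$$TX=P+\hbar P^\vee,\qquad P=\sum_{e:i\to j}t_e\operatorname{Hom}(V_i,V_j)+\sum_i\operatorname{Hom}(W_i,V_i)-\sum_i\operatorname{End}V_i .$$
Our $\hbar$ is the inverse of the one in [MO, OS]. Let $L_\lambda=\bigotimes_i(\det V_i)^{\lambda_i}$, and extend $c_1(\lambda)=c_1(L_\lambda)$ linearly to $\lambda\in\mathbb C^I$.

Let $H(X)$ be $T$-equivariant cohomology. Let $K(X)$ be topological $T$-equivariant K-theory over $\mathbb Q$, with $\hbar^{1/2}$ adjoined. The algebra $H(X)$ is generated over $H(\mathrm{pt})$ by the Chern classes of the $V_i$ [MN].

By the Białynicki-Birula decomposition, $H(X)$ and $K(X)$ are free modules. We regard operators on them as matrices depending on $t\in\operatorname{Lie}T$ and on $e^{2\pi it}$ respectively, and we write $\hbar=e^{2\pi ih}$. The Chern character $\operatorname{Ch}E=\sum e^{2\pi ix}$, summed over the Chern roots of $E$, is entire in $t$ and invertible near $t=0$.

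### 2.2. Stable envelopes

Split $w=w_1+w_2$ and let $A=\mathbb C^*$ scale the first summand. Then
$$X^A=\bigsqcup_{v_1+v_2=v}\mathcal M(v_1,w_1)\times\mathcal M(v_2,w_2).$$
We add a variable $a\in\mathbb C$ to the framing parameters of the first summand and put $u=e^{2\pi ia}$. When $a$ is not mentioned, it is $0$.

The normal bundle of $X^A$ is $N_+\oplus N_-$, with Chern roots $a+n$ and $h-a-n$ respectively. Put $N=\operatorname{rk}N_+=d(X)-d(X^A)$. Let $P_\pm$ be the parts of $P|_{X^A}$ of $A$-weight $\pm1$.

Fix $\theta\in\mathbb R^I$ whose entries are at least $1$ and linearly independent over $\mathbb Q$. An operator on $H(X^A)$ or $K(X^A)$ is a sum of *blocks* that change $v_1$ by some $\delta\in\mathbb Z^I$. Its *diagonal* is the block $\delta=0$. It is *lower* if all its blocks have $(\theta,\delta)\le0$, and *upper* if they all have $(\theta,\delta)\ge 0$. Such an operator is *unipotent* if its diagonal is $1$.

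The *walls* in $\mathbb R^I$ are the hyperplanes $(s,\beta)\in\mathbb Z$ with $0<\beta\le v$. For the two chambers, the polarization $P$, and a slope $s$ off the walls, there are stable envelopes
$$\operatorname{Stab}_\pm:H(X^A)\to H(X),\qquad \operatorname{St}^\pm_s:K(X^A)\to K(X).$$
Let $\operatorname{res}$ denote restriction to $X^A$. We use the following properties; see [MO, Ch. 3], [O1, §9] and [OS, §2].

**(S1)** Stable envelopes are supported on the full attracting sets.

**(S2)** We have $\operatorname{res}\operatorname{Stab}_\pm=\mathsf{eu}_\pm\,\sigma^\pm$ and $\operatorname{res}\operatorname{St}^\pm_s=\widehat{\mathsf{eu}}_\pm\,\sigma_s^\pm$. Here $\sigma^\pm$ and $\sigma^\pm_s$ are unipotent, with off-diagonal blocks $\delta=\mp\beta$ for $\beta>0$, and
$$\mathsf{eu}_\pm=(-1)^{\operatorname{rk}P_\pm}e(N_\mp),\qquad \widehat{\mathsf{eu}}_\pm=\frac{(-1)^{\operatorname{rk}P_\pm}}{\det(P_++P_-)^{1/2}}\prod_{\nu\in N_\mp}(\nu^{1/2}-\nu^{-1/2}).$$

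**(S3)** The block $\delta$ of $\sigma^\pm_s$ is rational in $u$ and is $O(|u|^{(s,\delta)})$ as $u\to0,\infty$. For $\delta\ne0$ it is therefore $o(|u|^{(s,\delta)})$.

**(S4)** Stable envelopes compose when the splitting of $w$ is refined (the triangle lemma). Exchanging $w_1$ and $w_2$ exchanges the two chambers.

### 2.3. The connection

The following facts are from [MO, Chs. 4, 5, 10]. We have
$$\operatorname{Stab}_-^{-1}\operatorname{Stab}_+=1+hr/a+O(a^{-2}).$$
The operator $r$ acts on nonlocalized cohomology. It is symmetric under exchange of the factors, and stable envelopes intertwine $r_{(12),3}$ with $r_{13}+r_{23}$. Its blocks $r_\delta$ satisfy
$$\operatorname{Stab}_\pm^{-1}c_1(\lambda)\operatorname{Stab}_\pm=c_1(\lambda)\otimes1+1\otimes c_1(\lambda)+a(\lambda,v_1)-h\sum_{\beta>0}(\lambda,\beta)r_{\mp\beta}.\tag{1}$$

Take $w_1=w_2$ with equal framing parameters, and let $\mathbf m$ multiply the two tensor factors. Put $\Omega_\beta=\mathbf m(r_\beta)$. For $y\in\mathbb C^I$ and $z^\beta=e^{(y,\beta)}$, define
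$$\nabla=\mathrm d+Q(\mathrm dy),\qquad Q(\lambda)=c_1(\lambda)-h\sum_{0<\beta\le v}(\lambda,\beta)\frac{z^\beta}{1-z^\beta}\,\Omega_\beta.\tag{2}$$

By [MO, Theorem 10.2.1], this flat connection is the quantum connection up to a scalar term. Precisely, the Gromov–Witten variable is $(-1)^{(c_1(P),\beta)}z^\beta$, and $\Omega_\beta$ must be replaced by $\Omega_\beta-\omega_\beta$, where $\omega_\beta=\Omega_\beta(1)$ is a constant. This replacement multiplies flat sections by the scalar $\prod_\beta(1-z^\beta)^{h\omega_\beta}$, so we work with (2).

The properties of $r$ give
$$\operatorname{Stab}_\pm^{-1}\Omega_\beta\operatorname{Stab}_\pm=\Omega_\beta\otimes1+1\otimes\Omega_\beta+r_\beta+r_{-\beta}.$$
With $Q_0=Q\otimes1+1\otimes Q$, it follows from (1) that
$$Q^\pm(\lambda):=\operatorname{Stab}_\pm^{-1}Q(\lambda)\operatorname{Stab}_\pm=Q_0(\lambda)+a(\lambda,v_1)-h\sum_{\beta>0}(\lambda,\beta)\frac{r_{\mp\beta}+z^\beta r_{\pm\beta}}{1-z^\beta}.\tag{3}$$

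On the convex base region $\{\operatorname{Re}y_i<0\text{ for all }i\}$ we use the fundamental solution
$$\Psi=Y(z)\,e^{-c_1(y)}\,\Gamma_X,\qquad \Gamma_X=(2\pi i)^{-d}e^{\pi ic_1(P)}\prod_{x\in TX}\Gamma(1+x)\cdot\operatorname{Ch}.\tag{4}$$
Here $Y(z)$ is the Frobenius series with $Y(0)=1$. The matrix $\Psi:K(X)\to H(X)$ is meromorphic in $t$, and it is holomorphic and invertible near $t=0$.

For any $s\in\mathbb R^I$, put $s_\pm=s\pm\epsilon\theta$. Here $\epsilon>0$ is sufficiently small for the finitely many dimension vectors under consideration. Let
$$\ell_\pm=\{x\theta+2\pi is_\pm: x\in\mathbb R\}.$$
The loop $\gamma_s$ leaves the base region along $\ell_-$, moves to $\ell_+$ at some $x>0$, and returns along $\ell_+$. It encircles $2\pi is$ counterclockwise in the line $2\pi is+\mathbb C\theta$. Continuation along $\gamma_s$ takes $\Psi$ to $\Psi M_s$, and this defines the monodromy $M_s$.

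### 2.4. Wall operators

Put
$$R^\pm=(\operatorname{St}^\pm_{s_+})^{-1}\operatorname{St}^\pm_{s_-},\qquad \mathsf R=\hbar^{-N/2}R^+,\qquad \Delta(g)=(\operatorname{St}^+_{s_-})^{-1}g\operatorname{St}^+_{s_-}.$$
Then $\mathsf R_{21}=\hbar^{-N/2}R^-$. The entries of $R^\pm$ are Laurent polynomials, by Lemma 1 below.

Take $w_1=w_2=w$ with equal framing parameters, and write
$$R^+=1+\sum_{\beta>0}\sum_jf_{\beta,j}\otimes e_{\beta,j},$$
where $f_{\beta,j}$ lowers $v$ by $\beta$ and $e_{\beta,j}$ raises it by $\beta$. Define $B_s$ on $K(\mathcal M(v,w))$ by the finite recursion
$$B_s^{(v)}=1-\sum_{0<\beta\le v}\hbar^{-(\beta,\,w-Cv+C\beta)/2}\sum_je_{\beta,j}\,B_s^{(v-\beta)}f_{\beta,j}.\tag{5}$$
Let $\check R=\mathrm{flip}\circ\mathsf R$. Since $N=(v_1,w_2)+(v_2,w_1)-(v_1,Cv_2)$, the recursion says that $\mathsf U=\hbar^dB_s$ is the unique $v$-preserving solution of
$$\operatorname{tr}_2\big((1\otimes\mathsf U)\check R\big)=1.\tag{6}$$

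We now compare $B_s$ with the operators of [OS]. There $\mathsf R$ is the universal $R$-matrix of the wall Hopf algebra, which has coproduct $\Delta$ and antipode $S$. The dynamical operator $\mathbf B_s(z)$ is defined by
$$\mathsf R_{21}\,z^{-v_1}\mathbf J=\mathbf J\,\hbar^{-N/2}z^{-v_1},\qquad \mathbf B_s(z)=\mathbf m\big((1\otimes S)\mathbf J^{-1}\big),\tag{7}$$
where $\mathbf J$ is upper unipotent. In [OS], $z$ is then multiplied by powers of $\hbar^{1/2}$ and of the difference step $q$. These shifts affect none of our statements.

Write $\mathsf R=\sum p_j\otimes p_j'$. Drinfeld's element $\sum S(p'_j)p_j$ has inverse $\mathbf m((1\otimes S)\mathsf R_{21}^{-1})$ [Dr]. It solves (6), because $\sum p_jp_k\otimes p'_kS(p'_j)=1\otimes1$. So it equals $\mathsf U$.

Finally, $\mathbf J^{-1}\to\hbar^{-N/2}\mathsf R_{21}^{-1}$ as $z\to\infty$, and $\mathbf m((1\otimes S)\hbar^{-N/2})=\hbar^d$. Hence
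$$\mathbf B_s(\infty)=\hbar^d\,\mathbf m\big((1\otimes S)\mathsf R_{21}^{-1}\big)=B_s^{-1}.\tag{8}$$

### 2.5. The theorems

**Theorem A (monodromy).** *For every quiver, all $v,w$, and every $s\in\mathbb R^I$,*
$$M_s=B_s=\mathbf B_s(\infty)^{-1}.$$
*In the framing $\Psi$, the monodromy group of $\nabla$ on $(\mathbb C^*)^I\setminus\bigcup_{0<\beta\le v}\{z^\beta=1\}$ is generated by the line bundles $L_\lambda$ and by the $B_s$ with $s$ on exactly one wall. In particular, its matrix entries are Laurent polynomials in the K-theoretic equivariant parameters.*

It suffices to prove this for $t$ near $0$, since all the matrices are meromorphic in $t$.

To state the degeneration, identify $K(X)$ with $H(X)$ near $t=0$ by $(2\pi i)^{-d}\operatorname{Ch}$. Grade $H(X)$ by complex degree minus $d$. Then $\operatorname{Stab}_\pm$, $r_\beta$ and $\Omega_\beta$ have degree $0$.

The *cohomological scaling* multiplies the degree $k$ part of an operator by $\kappa^k$. For example, it sends $\hbar$ to $e^{2\pi i\kappa h}$ and $L_\lambda$ to $e^{2\pi i\kappa c_1(\lambda)}$. We also set $q=e^{-2\pi i\kappa}$.

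For $\lambda\in\mathbb Z_{>0}^I$ and generic $s_0$, let
$$\mathbf M_\lambda(z)=L_\lambda\prod_s\mathbf B_s(z).$$
The ordered product runs over the points where the segment from $s_0$ to $s_0-\lambda$ meets the walls. By the main theorem of [OS], for $s_0$ small and anti-ample this is the quantum difference operator, up to a scalar factor.

**Theorem B (degeneration).** *For every quiver and all $v,w$, under the cohomological scaling,*
$$\mathbf M_\lambda(z)=1+2\pi i\kappa\,Q(\lambda)+O(\kappa^2)$$
*away from the divisors $z^\beta=1$. Thus the equation $\psi(q^\lambda z)=\mathbf M_\lambda(z)\psi(z)$ degenerates to $\nabla\psi=0$.*

## 3. Wall $R$-matrices

**Lemma 1.** *Let $\operatorname{Attr}\subset X$ be the closed set of points attracted to $X^A$ in a given chamber. Each stable envelope for that chamber is an isomorphism onto the kernel of restriction to $X\setminus\operatorname{Attr}$. Consequently $R^\pm$ has Laurent polynomial entries.*

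*Proof.* By (S1), the envelope lifts to cohomology or K-theory with supports in $\operatorname{Attr}$. That group is filtered by the attracting manifolds of the fixed components $F$, ordered by $(\theta,v_1)$. By the Thom isomorphism, the graded pieces are $H(F)$ or $K(F)$.

The normalization (S2) makes the lift an isomorphism on each graded piece. So the image of the envelope is the stated kernel. Injectivity also follows from (S2). ∎

By (S2), the full $R$-matrix of slope $s'$ factors as
$$\mathcal R_{s'}:=(\operatorname{St}^-_{s'})^{-1}\operatorname{St}^+_{s'}=(\sigma^-_{s'})^{-1}\rho\,\sigma^+_{s'},\qquad \rho=\prod_{\nu\in N_+}\frac{\hbar^{-1/2}\nu-\hbar^{1/2}}{\nu-1}.\tag{9}$$
For $u>0$ and an operator $g$, write $\tilde g=u^{-(s,v_1)}g\,u^{(s,v_1)}$.

**Lemma 2.** *The operators $\tilde R^\pm$ do not depend on $u$. Writing $R^\pm$ for their constant values, we have the following limits.*

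| | $u\to0$ | $u\to\infty$ |
|---|---|---|
| $\tilde{\mathcal R}_{s_-}$ | $(R^-)^{-1}\hbar^{N/2}$ | $\hbar^{-N/2}R^+$ |
| $\tilde{\mathcal R}_{s_+}$ | $\hbar^{N/2}(R^+)^{-1}$ | $R^-\hbar^{-N/2}$ |

*Proof.* In either chamber, (S3) says that the block $\delta$ of $\tilde\sigma_{s_\pm}$ is $O(u^{\pm\epsilon(\theta,\delta)})$ at both ends. The blocks of $\sigma_{s_\pm}$ are rational and do not change as $\epsilon$ decreases. So $\tilde\sigma_{s_\pm}$ is bounded at both ends.

Hence $\tilde R^\pm=(\tilde\sigma^\pm_{s_+})^{-1}\tilde\sigma^\pm_{s_-}$ is a finite sum of powers of $u$ that is bounded at both ends. It is therefore constant.

The same estimate shows that $\tilde\sigma^+_{s_-}$ and $\tilde\sigma^-_{s_+}$ tend to $1$ as $u\to0$, and that $\tilde\sigma^+_{s_+}$ and $\tilde\sigma^-_{s_-}$ tend to $1$ as $u\to\infty$. Also $\rho\to\hbar^{N/2}$ at $0$ and $\rho\to\hbar^{-N/2}$ at $\infty$. Substitute these limits in (9). ∎

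The next lemma is Drinfeld's coproduct formula. We derive it directly from (6).

**Lemma 3.** $\Delta(\mathsf U)=(\mathsf U\otimes\mathsf U)(\mathsf R_{21}\mathsf R)^{-1}$.

*Proof.* By (S4), $\mathcal R_{s_-}$ satisfies the Yang–Baxter equation and
$$(\Delta\otimes1)\mathcal R=\mathcal R_{13}\mathcal R_{23},\qquad(1\otimes\Delta)\mathcal R=\mathcal R_{13}\mathcal R_{12}.$$
Since $\mathsf R=\lim_{u\to\infty}\tilde{\mathcal R}_{s_-}$, the same relations hold for $\mathsf R$.

Let $\tau_i$ be $\check R$ acting in positions $i,i+1$ of a fourfold tensor product, starting from the framings $w_1,w_2,w_1,w_2$. The $\tau_i$ satisfy the braid relations. Under $\Delta\otimes\Delta$, the operator $\check R$ becomes $\tau=\tau_2\tau_1\tau_3\tau_2$, and $\tau_3\tau=\tau\tau_1$. Applying (6) twice gives
$$\begin{aligned}\operatorname{tr}_{34}(\mathsf U_3\mathsf U_4\tau_3^{-2}\tau)&=\operatorname{tr}_{34}(\mathsf U_3\mathsf U_4\tau)\,\tau_1^{-2}=\operatorname{tr}_3(\mathsf U_3\tau_2\tau_1\tau_2)\,\tau_1^{-2}\\&=\operatorname{tr}_3(\mathsf U_3\tau_1\tau_2\tau_1)\,\tau_1^{-2}=1.\end{aligned}$$
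All these traces are finite sums in each weight. So $(\mathsf U\otimes\mathsf U)\check R^{-2}$ satisfies the equation that characterizes $\Delta(\mathsf U)$. ∎

## 4. Stable envelopes as Beals–Coifman solutions

Fix $v$, $w_1$, $w_2$ and $s$. Put $D=(\theta,v_1)$, and choose $\eta>0$ with $8\eta(1+\|D\|)<1$.

Choose a Hermitian norm on $H(X^A)$ in which the components of $X^A$ are orthogonal and the nilpotent operator $c_1(\theta)|_{t=0}$ has norm less than $\eta/8$. This is achieved by rescaling a homogeneous basis.

We take $t$ in a ball about $0$, which we shrink finitely many times. The variable $a$ is unrestricted. Throughout, $\operatorname{Re}y=x\theta$ and $\operatorname{Im}y$ is bounded. We may assume that:

- all tangent weights at $a=0$ have modulus less than $\eta$;
- $\|Q_0(\theta)\|<\eta/4$ on $\ell_\pm$ and for $|x|\ge1$.

The solution $\Psi_0=\Psi\otimes\Psi$ for $X^A$ does not depend on $a$, and $\Psi_0^{\pm1}=O(e^{\eta|x|/4})$.

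### 4.1. The shift equation

Put $F_\pm=\Psi_0^{-1}z^{\mp v_1/2}\operatorname{Stab}_\pm^{-1}\Psi$. By (3), $F_\pm$ solves the following equation with $b=a\pm\frac12$:
$$\mathrm dF=-\big(b\,(\mathrm dy,v_1)+\mathcal W\big)F,\qquad \mathcal W=-h\sum_{\beta>0}\frac{(\mathrm dy,\beta)\,z^{\beta/2}}{1-z^\beta}\,\Psi_0^{-1}(r_\beta+r_{-\beta})\Psi_0.\tag{10}$$
Since $(\theta,\beta)\ge1$, we have, on $\ell_\pm$ and for $|x|\geq 1$,
$$z^{bv_1}\,\mathcal W\,z^{-bv_1}=O\big(|h|e^{-\eta|x|/2}\big)\qquad\text{when }|\operatorname{Re}b|<\tfrac12-\eta.\tag{11}$$

For such $b$, Volterra iteration gives a unique solution $J(y,b)$ of (10) with $z^{bv_1}J\to1$ as $x\to-\infty$. It is holomorphic in $b$. For fixed $y$ it grows at most exponentially in $|\operatorname{Im}b|$.

Put $g_\pm(a)=\Gamma_{X^A}^{-1}\,\mathsf{eu}_\pm^{-1}\operatorname{res}\Gamma_X$. Then
$$g_-(a+1)=g_+(a),\qquad g_+\operatorname{St}^+_{s'}=G(a)\,\sigma^+_{s'},\qquad G(a)=\prod_n\frac{\Gamma(1+a+n)}{\Gamma(1+a+n-h)},\tag{12}$$
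where $G$ acts on $K(X^A)$ through $\operatorname{Ch}$. The first identity follows from $\Gamma(1+\xi)=\xi\Gamma(\xi)$; the factor $e^{\pi ic_1(P)}$ supplies the sign $(-1)^{\operatorname{rk}P_+-\operatorname{rk}P_-}$. The second follows from (S2) and $\Gamma(1+\xi)\sin\pi\xi=\pi\xi/\Gamma(1-\xi)$.

The operator $G$ is diagonal, and it is holomorphic and invertible for $\operatorname{Re}a>-1+\eta$. By Stirling's formula, $G=a^{hN}(1+O(1/a))$ there.

**Lemma 4.** *We have $F_\pm=J(y,a\pm\frac12)\,g_\pm(a)$ on the strip where $J$ is defined. Consequently, for all $a$,*
$$\Psi(a+1)=\operatorname{Stab}_-(a+1)\,z^{-v_1}\operatorname{Stab}_+(a)^{-1}\,\Psi(a).\tag{13}$$

*Proof.* Put $Y^+=\operatorname{Stab}_+^{-1}Y\operatorname{res}^{-1}\mathsf{eu}_+$. With $b=a+\frac12$,
$$z^{bv_1}F_+=\Psi_0^{-1}\,\big[z^{av_1}Y^+z^{-av_1}\big]\,e^{-c_1(y)}\Gamma_{X^A}\,g_+,$$
where $c_1(y)$ is taken on $X^A$ at $a=0$.

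As $x\to-\infty$ we have $Y^+=(\sigma^+)^{-1}+O(e^x)$, and $\sigma^+$ is lower unipotent. So for generic $a$ with $-2\eta<\operatorname{Re}a<-\eta$, the bracket is $1+O(e^{-\eta|x|})$. The outer factors enlarge this error by at most $O(e^{\eta|x|/2})$. Hence the right side tends to $g_+$.

Thus $F_+=Jg_+$ for these $a$, and on the whole strip by meromorphic continuation. The same argument with $\eta<\operatorname{Re}a<2\eta$ applies to $F_-$. Now (12) gives $F_-(a+1)=F_+(a)$, which is (13). ∎

### 4.2. Cancellation of poles

From now on $b=a+\frac12$. Let $s'$ be $s_+$ or $s_-$, and let $\ell$ be the corresponding line. Put $\Phi=F_+\operatorname{St}^+_{s'}$, continued along $\ell$. By (13),
$$\Phi(a+1)=\mathcal K\,\Phi(a),\qquad\mathcal K=\Psi_0^{-1}z^{-v_1/2}\,(\operatorname{Stab}_+^{-1}\operatorname{Stab}_-)(a+1)\,z^{-v_1/2}\Psi_0.\tag{14}$$

**Lemma 5.** *The matrix $\Phi$ is holomorphic for $\operatorname{Re}a>-1+\eta$. At the point $x=-1$ of $\ell$, it grows at most exponentially in $|\operatorname{Im}a|$ on closed vertical strips in this half-plane.*

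*Proof.* For $-1+\eta<\operatorname{Re}a<-\eta$, both claims follow from $\Phi=JG\sigma^+_{s'}$.

Next let $|\operatorname{Re}a|<2\eta$. Put $c^+=Q^+|_{z=0}$ and write
$$\operatorname{Stab}_+^{-1}\Psi\operatorname{St}^+_{s'}=\hat Y\,e^{-c^+(y)}\,\Theta,\qquad \hat Y=\operatorname{Stab}_+^{-1}Y\operatorname{Stab}_+,\qquad\Theta=\operatorname{Stab}_+^{-1}\Gamma_X\operatorname{St}^+_{s'}.$$
We have $\|c^+(\theta)-aD\|<\eta/4$, and $i(\operatorname{Im}a)D$ is skew-Hermitian. Hence $\|e^{\xi c^+(\theta)}\|\le e^{|\xi|/4}$ for real $\xi$. For $x\le-1$,
$$\hat Y(x)=1-\int_{-\infty}^xe^{-(x-x')c^+(\theta)}\,(Q^+-c^+)(\theta)\big|_{x'}\,\hat Y(x')\,e^{(x-x')c^+(\theta)}\,dx'.$$
The kernel is $O(e^{x'/2})$, uniformly in $a$. So $\hat Y$ is holomorphic and bounded on this strip.

By Lemma 1, every homogeneous term of $\Gamma_X\operatorname{St}^+_{s'}(E)$ lies in the image of $\operatorname{Stab}_+$. Thus the meromorphic germ of $\Theta$ at $(t,a)=0$ is a formal power series, and so it is holomorphic.

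Moreover, $\Theta=(\sigma^+)^{-1}\Gamma_{X^A}G\sigma^+_{s'}$ has at most exponential growth. In the strip it can have poles only where $\pm a$ equals a tangent weight evaluated at $t$. For small $t$, these points lie in the neighbourhood of $(t,a)=0$ just treated.

This proves the lemma for $-1+\eta<\operatorname{Re}a<2\eta$, a strip of width greater than $1$. The operator $\mathcal K$ is rational in $a$, with poles only in $|a+1|<\eta$. So (14) extends both claims to the right. ∎

### 4.3. Identification of $\Phi$

We recall the construction of [BC] for a small potential.

**Lemma 6.** *For $\operatorname{Re}b\ge0$, equation (10) has a solution $m(x,b)z^{-bv_1}$ on $\ell$ with the following properties.*

1. *The function $m$ is continuous in $b$ and holomorphic for $\operatorname{Re}b>0$. Both $m$ and $m^{-1}$ are uniformly bounded.*
2. *Uniformly in $x$, $m=1+O(1/b)$.*
3. *For $\operatorname{Re}b>0$, $m\to1$ as $x\to-\infty$, and $m$ tends to a diagonal operator $\Lambda(b)$ as $x\to+\infty$.*

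*Moreover, for $\operatorname{Re}b=0$, the function $j=Jz^{bv_1}$ is $1+O(1/b)$ on $\ell$.*

*Proof.* On $\ell$ write $\mathcal W=\mathcal W(x)\,dx$. We need $m'=-b[D,m]-\mathcal Wm$. Solve, block by block,
$$m_\delta(x)=1_\delta-\int_{x_\delta}^xe^{-b(\theta,\delta)(x-x')}(\mathcal Wm)_\delta(x')\,dx',$$
where $x_\delta=-\infty$ if $(\theta,\delta)\ge0$ and $x_\delta=+\infty$ otherwise.

The exponentials have modulus at most $1$, and $\|\mathcal W\|_{L^1}=O(|h|)$. So for small $t$ the equation reads $m=1+\mathcal Im$, where $\mathcal I$ has norm at most $1/3$ on bounded functions. The Neumann series gives (1).

The potential $\mathcal W$ has zero diagonal, and $\mathcal W$ and $\mathcal W'$ decay exponentially. Integration by parts therefore gives $\mathcal I1=O(1/b)$, which proves (2). Dominated convergence gives (3).

For $\operatorname{Re}b=0$, the function $j$ solves the same equation with every $x_\delta=-\infty$, and the same estimate applies. ∎

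**Proposition 7.** *On $\ell$, for $\operatorname{Re}b>0$,*
$$\Phi=m(x,b)\,z^{-bv_1}\,G(a).$$

*Proof.* Write $\Phi=m\,z^{-bv_1}Z(a)$, with $Z$ independent of $x$. By Lemmas 5 and 6, $Z$ is holomorphic for $\operatorname{Re}b>0$ and continuous for $\operatorname{Re}b\ge0$. It grows at most exponentially on vertical strips. We show that $\Xi=G^{-1}Z$ equals $1$.

*Triangularity.* Let $0<\operatorname{Re}b<\frac12-\eta$. The constant matrix $J^{-1}mz^{-bv_1}$ equals $\lim_{x\to-\infty}z^{bv_1}mz^{-bv_1}$. By Lemma 6, this limit is lower unipotent. Since $\Phi=JG\sigma^+_{s'}$, the matrix $Z$ is lower with diagonal $G$. By analytic continuation this holds for all $\operatorname{Re}b>0$.

*Periodicity.* By (14),
$$Z(a+1)Z(a)^{-1}=z^{bv_1}\big[z^{v_1}m(x,b+1)^{-1}\,\mathcal K\,m(x,b)\big]z^{-bv_1}.$$
The bracket is $O(e^{c|x|})$, with an exponent $c$ independent of $a$. So the block $\delta$ of the right side is $O(e^{(\operatorname{Re}b)(\theta,\delta)x+c|x|})$.

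If $\delta\ne0$ and $\operatorname{Re}b$ is large, this tends to $0$ at one end of $\ell$. The left side is independent of $x$, so it is diagonal and equals $G(a+1)G(a)^{-1}$. Hence $\Xi(a+1)=\Xi(a)$. Together with the growth bound, this shows that $\Xi$ is a Laurent polynomial in $u$.

*Degree bound.* Take $\operatorname{Re}b=0$ and $x=0$, and put $E=e^{2\pi ib(s',v_1)}$. From $\Phi=JG\sigma^+_{s'}$ we get
$$E^{-1}\Xi E=\big(G^{-1}m^{-1}j\,G\big)\big(E^{-1}\sigma^+_{s'}E\big).$$
Let $\operatorname{Im}b\to\pm\infty$. The first factor is $1+O(|b|^{-1+2|h|\|N\|})$, which tends to $1$ because $h$ is small. The second factor tends to $1$ by (S3).

So the block $\delta$ of $\Xi-1$ is a Laurent polynomial that is $o(|u|^{(s',\delta)})$ at both ends of the ray $u<0$. It therefore vanishes. ∎

## 5. The coproduct of the monodromy

Write $M=M_s$ and $M_0=M_s\otimes M_s$. Put
$$\Pi^\pm(a)=(\operatorname{St}^\pm_{s_+})^{-1}M\operatorname{St}^\pm_{s_-}.$$
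The operator multiplying $\Psi(a)$ in (13) is entire in $y$. Hence $M$ and $\Pi^\pm$ are $1$-periodic in $a$.

**Lemma 8.** *The operators $\Pi^\pm$ are entire in $a$ and have diagonal $M_0$. The operator $\Pi^+$ is upper, and $\Pi^-$ is lower.*

*Proof.* By (S4) it suffices to treat $\Pi^+$. Let $\Phi_\pm$ and $\Lambda_\pm$ be the objects of §4 for $s'=s_\pm$. Continue $\Phi_\pm$ along $\ell_\pm$ into the region $x>0$. There the definitions give
$$\Pi^+=\Phi_+^{-1}M_0\Phi_-.$$
By Proposition 7 this is holomorphic for $\operatorname{Re}b>0$. By periodicity it is entire.

Let $0<\operatorname{Re}b<\frac12-\eta$. By (11), the limits $\lim_{x\to+\infty}z^{bv_1}\Phi_\pm$ exist and do not depend on $\operatorname{Im}y$. Computing them on $\ell_\pm$ with Proposition 7 and Lemma 6 shows that they are upper, with diagonals $\Lambda_\pm G$.

Thus $\Pi^+$ is upper with diagonal $G^{-1}\Lambda_+^{-1}M_0\Lambda_-G$. By analytic continuation this holds for all $\operatorname{Re}b>0$.

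This diagonal is periodic in $a$. It tends to $M_0$ as $\operatorname{Re}a\to+\infty$, because $\Lambda_\pm\to1$ and $a^{hN}$ commutes with diagonal operators. So it equals $M_0$. ∎

**Proposition 9.** *At $a=0$,*
$$\Delta(M)=(R^+)^{-1}\cdot M_0\cdot\hbar^{-N/2}(R^-)^{-1}\hbar^{N/2}.\tag{15}$$
*Moreover, $\vartheta=\hbar^dM$ satisfies $\Delta(\vartheta)=(\vartheta\otimes\vartheta)(\mathsf R_{21}\mathsf R)^{-1}$.*

*Proof.* By definition,
$$\mathcal R_{s_+}\Pi^+=\Pi^-\mathcal R_{s_-}.$$
The four limits in Lemma 2 are triangular and invertible. Hence $\mathcal R_{s_\pm}$ factors uniquely as a lower operator times an upper unipotent operator $\Upsilon_\pm$. These factors are rational in $u$, and the limits of $\tilde\Upsilon_\pm$ are the corresponding factors of the limits in Lemma 2.

By Lemma 8, comparing the upper unipotent factors of the two sides gives
$$\Pi^+=\Upsilon_+^{-1}M_0\Upsilon_-.$$
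So $\Pi^+$ is rational in $u$. It has no poles in $\mathbb C^*$, so it is a Laurent polynomial.

By Lemma 2, $\tilde\Pi^+$ has finite limits at $0$ and $\infty$, and it is therefore constant. The two limits give, at $u=1$,
$$\Pi^+=M_0\,\hbar^{-N/2}(R^-)^{-1}\hbar^{N/2}=\hbar^{N/2}(R^-)^{-1}\hbar^{-N/2}M_0.\tag{16}$$
Since $\Delta(M)=(R^+)^{-1}\Pi^+$, this proves (15).

We have $\vartheta\otimes\vartheta=\hbar^{d(X)-N}M_0$. The second equality in (16) says that $\vartheta\otimes\vartheta$ commutes with $R^-$. Exchanging $w_1$ and $w_2$ shows that it also commutes with $R^+$. Now (15) reads $\Delta(\vartheta)=\mathsf R^{-1}(\vartheta\otimes\vartheta)\mathsf R_{21}^{-1}$, and the last assertion follows. ∎

## 6. Rigidity and the proof of Theorem A

**Lemma 10.** *Let $g$ be a family of operators on the spaces $K(\mathcal M(v,w))$, for all $v,w$, each holomorphic and invertible near $t=0$. Assume that:*

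1. *$g=1$ when $v=0$;*
2. *$\Delta(g)=g\otimes g$ for every ordered splitting of $w$;*
3. *$\det(g-1)=0$ on $K(\mathcal M(\alpha_i,3\alpha_i))$ for every $i$.*

*Then $g=1$.*

*Proof.* We use $\operatorname{Ch}$ to view $g$ as acting on cohomology.

*Step 1: $g$ is multiplication by a class.* Apply (2) to both orderings of a splitting. It shows that $g\otimes g$ commutes with $\mathcal R_{s_-}$. By uniqueness of the triangular factorization (9), it commutes with $\rho$.

Consider the component $\mathcal M(v,w)\times\mathcal M(0,\alpha_i)$. There $N_+=\xi^{-1}V_i$, where $\xi$ is the extra framing variable, and $g\otimes1$ does not depend on $\xi$. Expanding $\log\rho$ at $\xi=\infty$ shows that $g$ commutes with $(1-\hbar^{-k})\,p_k(V_i)$ for all $k\ge1$. Here $p_k$ is the $k$th power sum of the K-theoretic Chern roots.

Hence $g$ commutes with the Chern classes of every $V_i$. By [MN], $g$ is multiplication by the class $g(1)$, which we also call $g$. The diagonal part of (2) now gives $g|_{X^A}=g\otimes g$.

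*Step 2: $g=1$ on $\mathcal M(\alpha_i,\alpha_i)$.* This variety is an affine space, so $g$ is a scalar $c(\xi)$, where $\xi$ is the framing variable. The eigenvalues of $g$ on $\mathcal M(\alpha_i,3\alpha_i)$ are $c(\xi_1),c(\xi_2),c(\xi_3)$. By (3), $\prod_k(c(\xi_k)-1)$ vanishes identically. So $c=1$.

*Step 3: the general case.* Let $X=\mathcal M(v,w)$ and $X'=\mathcal M(v,w+v)$. Denote the extra framing by $W'$, with maps $\mathsf i:W'\to V$ and $\mathsf j:V\to W'$.

Let $\mathcal U\subset X'$ be the open set where $\mathsf i$ is invertible. On $\mathcal U$ we may fix the gauge $\mathsf i=1$ and solve the moment map equation for $\mathsf j$. So $\mathcal U$ is a linear representation of the torus. Its origin lies in
$$\mathcal M(0,w)\times\prod_i\mathcal M(\alpha_i,\alpha_i)^{v_i}.$$
By Steps 1 and 2, $g=1$ at the origin. Hence $g|_{\mathcal U}=1$.

Let $\mathcal Z\subset X'$ be the locus where $\mathsf j=0$ and $W$ alone generates $V$. It is the vector bundle $\bigoplus_i\operatorname{Hom}(W'_i,V_i)$ over $X\times\mathcal M(0,v)=X$. So $g|_{\mathcal Z}$ is the pullback of the class $g$ on $X$.

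The intersection $\mathcal Z\cap\mathcal U$ is the frame bundle of the $V_i$. By the splitting principle, pullback from $X$ to this bundle is injective in cohomology that is also equivariant for the torus of $W'$. Hence $g=1$ on $X$. ∎

**Proof of Theorem A.** Put $g=B_sM_s^{-1}=\mathsf U\vartheta^{-1}$. We check the hypotheses of Lemma 10. Condition (1) is clear, and condition (2) follows from Lemma 3 and Proposition 9.

For condition (3), note that $K(\mathcal M(\alpha_i,3\alpha_i))$ has rank $3$. Both $B_s-1$ and $\Omega_{\alpha_i}$ factor through the rank one space with $v=0$.

Inside $\gamma_s$, the connection is either regular or has one simple pole, with residue $h\Omega_{\alpha_i}$. For small $t$ this residue is nonresonant. So $M_s$ is either $1$ or conjugate to $\exp(-2\pi ih\Omega_{\alpha_i})$. Thus $\operatorname{rk}(M_s-1)\le1$, and
$$\operatorname{rk}(g-1)=\operatorname{rk}(B_s-M_s)\le2.$$
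Lemma 10 gives $M_s=B_s$. The equality with $\mathbf B_s(\infty)^{-1}$ is (8).

It remains to identify generators. In the base region, $\Psi(y+2\pi i\lambda)=\Psi(y)L_\lambda^{-1}$. So it suffices to consider loops that are closed in the coordinate $y=\xi+2\pi is$, where $\xi,s\in\mathbb R^I$.

After a small perturbation, $s$ crosses the walls transversally and one at a time. Over a point $s$ off the walls, every $\xi$ is allowed. Over a point on exactly one wall, the allowed $\xi$ form two open half-spaces, containing $-\theta$ and $\theta$ respectively.

We can therefore deform the loop so that $\xi=-\theta$ throughout, except at crossings made in the second half-space. Each such crossing contributes some $\gamma_s^{\pm1}$. ∎

**Example.** Take one vertex, no edges, and $s=0$. For $w_1=w_2=1$ and $v=1$, the blocks $r_{\pm1}$ are the off-diagonal matrix units, and $R^\pm=1+(\hbar^{1/2}-\hbar^{-1/2})r_{\mp1}$.

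On $\mathcal M(1,1)$, formula (5) gives $B_0=\hbar^{-1}$. This is the monodromy of the solution $(1-z)^{-h}$. On $\mathcal M(1,2)=T^*\mathbb P^1$, formula (15) gives the eigenvalues $1$ and $\hbar^{-2}$. These agree with the eigenvalues $0$ and $2$ of $\Omega_1$.

## 7. Proof of Theorem B

All operators in this section are taken under the cohomological scaling. We write $\sum'$ for the sum over $\beta>0$ with $(s,\beta)\in\mathbb Z$.

**Lemma 11.** $R^\pm=1+2\pi i\kappa h\sum'r_{\mp\beta}+O(\kappa^2)$.

*Proof.* Put $\varphi=\operatorname{Stab}_+^{-1}\Psi\operatorname{St}^+_{s_-}$. Proposition 7 at $a=0$ gives
$$\varphi=z^{v_1/2}\,\Psi_0\,m(x,\tfrac12)\,z^{-v_1/2}\,G(0).$$
By (4) and the Frobenius recursion, $\Psi_0=1+O(\kappa)$. By (12), $G(0)=1+O(\kappa)$. Since $\mathcal W=O(\kappa)$, the Neumann series gives $m=1+O(\kappa)$. Hence $\varphi=1+O(\kappa)$.

The matrix $\varphi$ solves $\mathrm d\varphi=-\kappa Q^+(\mathrm dy)\varphi$, and its monodromy along $\gamma_s$ is $\Delta(M_s)$. Taking residues in (3), we obtain
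$$\Delta(M_s)=1-2\pi i\kappa h\,{\sum}'\big(\Omega_\beta\otimes1+1\otimes\Omega_\beta+r_\beta+r_{-\beta}\big)+O(\kappa^2).$$
Formula (15) is the unique lower–diagonal–upper factorization of this operator. Comparing the unipotent factors proves the lemma. ∎

Now solve (7) recursively in $\beta$. This writes $\mathbf J^{-1}-1$ as a sum, finite in each weight, of products of $k\ge1$ off-diagonal blocks of $R^-$. The coefficients are weight-dependent scalars. Their denominators are products of factors $1-z^{-\beta}\hbar^l$, so they are regular at $\kappa=0$ when $z^\beta\ne1$. At $\kappa=0$, the coefficient of the single block $R^-_\beta$ is $-1/(1-z^{-\beta})$.

Applying $1\otimes S$ reverses the order of the factors in the second tensor slot and changes the exponents $l$. Since $(1\otimes S)\mathsf R_{21}=\mathsf R_{21}^{-1}$, it also replaces each block of $R^-$ by the corresponding block of $(R^-)^{-1}$, times a power of $\hbar^{1/2}$.

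By Lemma 11 each of these blocks is $O(\kappa)$, and $\mathbf m$ preserves degrees. So the terms with $k\ge2$ are $O(\kappa^2)$. Therefore
$$\mathbf B_s(z)=1+\sum_{\beta>0}\frac{\mathbf m(R^-_\beta)}{1-z^{-\beta}}+O(\kappa^2)=1-2\pi i\kappa h\,{\sum}'\frac{z^\beta}{1-z^\beta}\,\Omega_\beta+O(\kappa^2).$$
Multiplying $z$ by powers of $q$ and $\hbar^{1/2}$ changes only the error term.

The segment from $s_0$ to $s_0-\lambda$ contains exactly $(\lambda,\beta)$ points $s$ with $(s,\beta)\in\mathbb Z$. Also $L_\lambda=1+2\pi i\kappa\,c_1(\lambda)+O(\kappa^2)$. Multiplying these expansions and comparing with (2) gives
$$\mathbf M_\lambda(z)=1+2\pi i\kappa\,Q(\lambda)+O(\kappa^2).\qquad∎$$
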